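\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\aver}[1]{\langle #1\rangle}

\title{Time-periodic sound waves for the\\ isentropic Euler equations in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear acoustics predicts that a uniform gas in a rigid container can vibrate
periodically. For plane waves the Euler equations contradict this prediction,
since every small non-trivial vibration ends in a shock. The known unforced
periodic sound waves rely on a non-constant entropy profile.

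This paper shows that no such profile is needed in three dimensions. For every
genuinely nonlinear pressure law, the isentropic Euler equations in a ball have
smooth, irrotational, non-steady, time-periodic solutions arbitrarily close to
rest. They bifurcate from all but finitely many radial acoustic modes, along an
uncountable set of amplitudes. The density is eliminated, and the resulting
equation is treated as a Cauchy problem in the radial variable with a redundant
condition at the wall. That condition involves small divisors. They are
controlled by the rotation number of the sound rays, which is shown to vary
with the amplitude.
\end{abstract}

\section{Introduction}

The tones of a cavity filled with gas are computed from the Neumann eigenvalues
of the Laplacian. This model is a linearization of the Euler equations, and the
terms it neglects steepen the wave a little in each period. Whether any tone
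survives as an exact solution, for all time, is a basic question of nonlinear
acoustics.

\paragraph{The nonlinear problem.}
The density $\rho$ and the velocity $v$ of an isentropic gas in a bounded
domain $X$ with outward normal $\nu$ solve
\begin{equation}\label{eq:euler}
 \partial_t\rho+\nabla\cdot(\rho v)=0,\quad
 \partial_tv+v\cdot\nabla v+\frac{\nabla p(\rho)}{\rho}=0\quad\mbox{in }X,
 \qquad v\cdot\nu=0\quad\mbox{on }\partial X.
\end{equation}
The rest state is $(\rho,v)=(1,0)$. The pressure $p$ is smooth near $1$, and
units are chosen so that $p'(1)=1$. The gas is genuinely nonlinear when
\[
 \beta:=1+\tfrac12p''(1)\neq0.
\]
For $p=\rho^\gamma/\gamma$ we have $\beta=(\gamma+1)/2$. Irrotational flows
consist of sound alone. The question considered here is whether
\eqref{eq:euler} has a smooth irrotational solution that is periodic in time
and not steady.

\paragraph{Shocks versus periodic motion.}
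In one dimension the answer is negative. By the work of Riemann \cite{Rie} and
Lax \cite{Lax}, every small non-constant smooth solution between two walls
breaks down, and Glimm and Lax \cite{GL} proved that the shocks then drive the
gas to rest. In $\R^3$, singularities form from arbitrarily small irrotational
data in spite of dispersion \cite{Sid,CM}.

Most of the search for periodic waves has therefore concerned gases with
variable entropy, which reflects sound. Majda, Rosales and Schonbek \cite{MRS}
and Pego \cite{Peg} found shock-free waves in an asymptotic model of this
effect. Temple and Young \cite{TY1,TY2} developed a theory for the full
one-dimensional $3\times3$ system, with pure tones around generic non-constant
entropy profiles. Theirs is the closest earlier work, and its mechanism is
absent from \eqref{eq:euler}. Periodic solutions are also known for hyperbolic
systems driven through a dissipative boundary \cite{Qu}. For spherical
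resonators, formal expansions indicate that forced oscillations may be free of
shocks \cite{Che,SMA}. To our knowledge, no non-steady periodic irrotational
solution of \eqref{eq:euler} with $\beta\ne0$ has been constructed in any
bounded domain.

\paragraph{Periodic solutions in a ball.}
We answer the question positively when $X$ is a ball in $\R^3$. The radial
modes of the unit ball have frequencies $j>0$ with $\tan j=j$.
Theorem~\ref{thm:main} shows that, if $\beta\neq0$, all but finitely many of
them give rise to $C^\infty$ periodic solutions of \eqref{eq:euler} with
\[
 \rho=1-\eps\,\frac{\sin jr}{jr}\cos\Omega t+O(\eps^2),\qquad
 \Omega=j+O(\eps^2),
\]
where $r$ is the distance to the center. The amplitude $\eps$ ranges over an
uncountable set that accumulates at $0$. There is no forcing, and neither the
container nor the pressure law is adjusted.

\paragraph{A Cauchy problem with a redundant boundary condition.}
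Our approach has parallels with Bal's treatment of ultrasound modulated EIT \cite{Bal}.
He removes the coefficient $\sigma$ from $\nabla\cdot\sigma\nabla u=0$ through
a pointwise relation with $|\nabla u|^2$. He then reads the result as a wave
equation whose Lorentzian metric depends on the solution, and solves it from
Cauchy data on part of the boundary. The data on the remaining part are
redundant. With two independent variables, he observes that time and space may
be exchanged. We make the same exchange, with $\rho$ in place of $\sigma$ and
Bernoulli's law in place of the power density. Cauchy data are posed at the
center, the radius serves as the evolution variable, and the condition at the
wall is the redundant one. These steps also have a history in gas dynamics:
the potential equation is classical, and evolution in the space variable is
used in \cite{TY1,TY2}.

\paragraph{Small divisors.}
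In the inverse problem, the redundant data are compatible because they are
measured. Here they must be made compatible, and the operator that carries the
center to the wall has small divisors. These are governed by the rotation
number of the null curves of the metric, which are the sound rays. The only
parameter available to move this number is the amplitude. The main new points
are that the rotation number does move with the amplitude
(Proposition~\ref{prop:twist}), and that a displacement of order $\eps^2$
suffices to lift all divisors above any given multiple of $\eps^2$
(Proposition~\ref{prop:arith}).

Several known devices enter the proof. Straightening characteristics inside a
Nash--Moser scheme comes from Plotnikov and Toland \cite{PT}, and treating the
conjugacy as an unknown from Iooss and Plotnikov \cite{IP}. Divisors bounded
away from zero are used by Bambusi \cite{Bam}, the splitting into regular and
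singular frequencies by Craig and Wayne \cite{CW}, and approximate inverses by
Zehnder \cite{Zeh}. The nested sets of Proposition~\ref{prop:arith} follow the
method of Peres and Schlag \cite{PS}.

\medskip

Section~\ref{sec:deriv} derives the equations for the potential and the rays.
Section~\ref{sec:approx} solves them to all orders in the amplitude and
selects the rotation numbers. Section~\ref{sec:lin} treats the linearized
Cauchy problem, and section~\ref{sec:exact} constructs the exact solutions.

\section{Derivation of a nonlinear system}\label{sec:deriv}

\paragraph{Elimination of the density.}
Fix a positive root $j$ of $\tan j=j$. Then $j>4$ and $\sin^2j=j^2/(1+j^2)$.
Since \eqref{eq:euler} is invariant under dilations of space-time, we may take
for $X$ the ball of radius $j$. With $\Delta=\partial_r^2+\frac2r\partial_r$,
the function
\[
 \psi(r)=\frac{\sin r}{r}\qquad\mbox{satisfies}\qquad
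 \Delta\psi=-\psi,\quad\psi'(j)=0 .
\]
Let $\varrho$ be the inverse of the enthalpy $\rho\mapsto\int_1^\rho p'(s)\,ds/s$.
We look for a potential $\phi(\tau,r)$ that is $2\pi$-periodic in
$\tau=\omega t$, and set
\begin{equation}\label{eq:bern}
 v=\nabla\phi,\qquad h=-\omega\phi_\tau-\tfrac12\phi_r^2,\qquad
 \rho=\varrho(h),\qquad c=\sqrt{p'(\rho)} .
\end{equation}
The momentum equation then holds. Note that $\varrho'(h)=\rho/c^2$ and
$c^2=1+\mu h+O(h^2)$, where $\mu=p''(1)=2\beta-2$. Conservation of mass becomes
$F=0$, where
\begin{equation}\label{eq:F}
\begin{aligned}
 F(\phi,\omega)&:=-\omega\rho_\tau-r^{-2}(r^2\rho\phi_r)_r\\
 &\phantom{:}=\frac{\rho}{c^2}\big(\omega^2\phi_{\tau\tau}
 +2\omega\phi_r\phi_{\tau r}+\phi_r^2\phi_{rr}-c^2\Delta\phi\big).
\end{aligned}
\end{equation}
We regard $\phi$ as an even function of $r$ on $Q=\T\times[-j,j]$, with
$\T=\R/2\pi\mathbb Z$. A smooth even function of $r$ is smooth on the closed
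ball. The condition at the wall is $\phi_r(\tau,\pm j)=0$.

\paragraph{Sound rays.}
The characteristic vector fields of \eqref{eq:F} are
$T_\pm=\omega\partial_\tau+(\phi_r\pm c)\partial_r$. An integral curve of
$T_+$ leaves the wall at $r=-j$, crosses the center, and returns to the wall
at $r=j$. The passage from departure to return is a diffeomorphism of $\T$. We
require it to be conjugate to a rotation. To this end, let
\[
 S=\tau-ar/j+\zeta(\tau,r),\qquad \zeta(\tau,j)=\zeta(\tau,-j),
\]
with $a\in\R$ and $\zeta\in C^\infty(Q)$, and impose the eikonal equation
\begin{equation}\label{eq:E}
 E:=S_r+mS_\tau=0,\qquad m=\frac{\omega}{c+\phi_r}.
\end{equation}
Then $S$ is constant along the rays, so $\tau+\zeta(\tau,j)$ increases by $2a$
at each crossing. Thus $2a$ is the rotation number.

\paragraph{Function spaces.}
Let $\cX$ be the space of triples $U=(\phi,\omega,\zeta)$ with $\omega\in\R$
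and $\phi,\zeta\in C^\infty(Q)$ such that
\begin{itemize}
\item $\phi$ is odd in $\tau$, even in $r$, and $\phi_r(\tau,j)=0$;
\item $\zeta(-\tau,-r)=-\zeta(\tau,r)$ and $\zeta(\tau,j)=\zeta(\tau,-j)$.
\end{itemize}
Let $\cY$ be the space of smooth pairs $(f,e)$ with $f$ odd in $\tau$ and even
in $r$, and $e(-\tau,-r)=e(\tau,r)$. We write $\|\cdot\|_s$, $s\in\mathbb N$,
for the $C^s$ norms, scalar components included. The system to be solved is
\[
 G(U,a):=(F,E)=0 .
\]
It holds at rest, where $U=(0,1,0)$ and $a=j$. Near this point, $G$ takes
values in $\cY$. Since $\phi_r/r=\int_0^1\phi_{rr}(\tau,tr)\,dt$, it is a
smooth map from $C^{s+2}$ to $C^s$, and $\|G(U,a)\|_s\le C_s\|U\|_{s+2}$. Here
we use that $\|U\|_s\ge\omega\geq\frac12$.

\section{Approximate solutions and their rotation number}\label{sec:approx}

\subsection{Expansion in the amplitude}

Two families of divisors will occur, namely $\sin na$ and
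\[
 d_n(a)=n\cos na-\frac{\sin na}{j}.
\]
The radial Neumann problem for $\Delta+n^2$ in $X$ is uniquely solvable exactly
when $d_n(j)\ne0$. By the choice of $j$, we have $d_1(j)=0$.

\begin{proposition}\label{prop:nonres}
We have $\sin nj\ne0$ for $n\ge1$ and $d_n(j)\neq0$ for $n\ge2$.
\end{proposition}
\begin{proof}
Since $e^{2ij}=(1+ij)/(1-ij)$, the number $j$ is transcendental. Indeed, by
Lindemann's theorem, the exponential of a non-zero algebraic number is not
algebraic. The equalities $\sin nj=0$ and $d_n(j)=0$ would give, respectively,
\[
 (1+ij)^n=(1-ij)^n,\qquad (1+ij)^n(1-inj)=(1-ij)^n(1+inj).
\]
These are polynomial equations for $j$ with algebraic coefficients. For the
stated values of $n$ they are not identities, as one sees on replacing $j$ by
$i$.
\end{proof}

We record the solution of a transport problem that will be used twice. Given
$e(S,r)$ on $Q$ with $e(-S,-r)=e(S,r)$, we seek $\alpha\in\R$ and a function
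$\Gamma$ with $\Gamma(-S,-r)=-\Gamma(S,r)$ such that
\begin{equation}\label{eq:transport}
 \Gamma_r-\alpha/j=e,\qquad \Gamma(y-a,j)=\Gamma(y+a,-j)\quad(y\in\T).
\end{equation}
Put $\Gamma=\Gamma_0(S)+\alpha r/j+\int_0^re(S,r')\,dr'$ with
$\Gamma_0=\sum_{n\geq1}\gamma_n\sin nS$. The boundary condition becomes
\begin{equation}\label{eq:cohom}
 \sum_{n\ge1}2\gamma_n\sin na\,\cos ny
 =2\alpha+\int_0^j\big(e(y-a,r)+e(y+a,-r)\big)\,dr .
\end{equation}
The integral is even in $y$. Its mean determines $\alpha$, and its other
Fourier coefficients determine the $\gamma_n$ when $\sin na\neq0$.

\begin{proposition}\label{prop:formal}
There is a smooth curve $\eps\mapsto(U_\eps,a_\eps)\in\cX\times\R$ such that
$G(U_\eps,a_\eps)$ vanishes to infinite order at $\eps=0$ and
\[
\begin{aligned}
 \phi_\eps&=\eps\psi\sin\tau+\eps^2\chi(r)\sin2\tau+O(\eps^3),&\qquad
 \omega_\eps&=1+\omega_2\eps^2+O(\eps^3),\\
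 \zeta_\eps&=\eps\zeta_1+O(\eps^2),& a_\eps&=j+a_2\eps^2+O(\eps^3).
\end{aligned}
\]
The function $\zeta_1$ contains only the frequencies $\pm1$ in $\tau$.
\end{proposition}
\begin{proof}
We construct formal power series whose coefficients are trigonometric
polynomials in $\tau$, starting from $\phi_1=\psi\sin\tau$. At order $k\ge2$,
the equation $F=0$ reads
\[
 (\partial_\tau^2-\Delta)\phi_k-2\omega_{k-1}\psi\sin\tau=f_k,
\]
where $f_k$ is a sine polynomial, even in $r$, determined by the previous
steps. The frequencies $n\ge2$ are solved by Proposition~\ref{prop:nonres}. At
frequency $1$, the solvability condition fixes $\omega_{k-1}$, and we take the
solution orthogonal to $\psi$ in $L^2(X)$. Since $f_2$ is a multiple of
$\sin2\tau$, we get $\omega_1=0$ and $\phi_2=\chi\sin2\tau$.

At order $k\ge1$, the equation $E=0$ reads
$(\partial_r+\partial_\tau)\zeta_k-a_k/j=e_k$ with $e_k$ known. In the
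variables $(\tau-r,r)$ this is \eqref{eq:transport} with $a=j$. Only finitely
many frequencies occur, so Proposition~\ref{prop:nonres} applies again. The
source $e_1$ has frequencies $\pm1$. Hence so does $\zeta_1$, and $a_1=0$.
Borel's lemma in the Fr\'echet space $\cX\times\R$ gives a smooth curve with
these Taylor coefficients.
\end{proof}

\subsection{Dependence of the rotation number on the amplitude}

\begin{proposition}\label{prop:twist}
As $j\to\infty$ along the roots of $\tan j=j$,
\begin{equation}\label{eq:twist}
 a_2=-\frac{\pi}{16}\,\beta^2\log j+O(1).
\end{equation}
\end{proposition}
\begin{proof}
In this proof, $O(\cdot)$ is uniform in $j$, and
$\aver f=\int_0^jf\,r^2dr$. The functions $\psi,\psi',\psi''$ are
$O((1+r)^{-1})$. Hence $\aver f=O(1)$ if $f$ is a quartic form in them, and
$\int_0^jf\,dr=O(1)$ if $f$ is a quadratic form in them.

\emph{The frequency.} The second-order terms in \eqref{eq:F} give
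\begin{equation}\label{eq:chi}
 (\Delta+4)\chi=\psi'^2-\tfrac\mu2\psi^2,\qquad\chi'(j)=0 .
\end{equation}
As $(\Delta+4)(\psi^2/2)=\psi'^2+\psi^2$, we have $\chi=\frac12\psi^2-\beta\eta$,
where $(\Delta+4)\eta=\psi^2$ and $\eta'(j)=0$. The coefficient of $\sin\tau$
in $f_3$ is
\[
 \Xi=\psi'\chi'-\tfrac\mu2\psi\Delta\chi-\mu\psi\chi
 +\mbox{a cubic form in }\psi,\psi',\psi''.
\]
The solvability condition is $2\omega_2\aver{\psi^2}=-\aver{\psi\Xi}$, and
$2\aver{\psi^2}=j\sin^2j$. Using
$\aver{\psi\psi'\chi'}=-\frac12\aver{\psi^2\Delta\chi}$ and \eqref{eq:chi}, we
find $\aver{\psi\Xi}=(2+\mu)\aver{\psi^2\chi}+O(1)$. Therefore
\begin{equation}\label{eq:om1}
 j\omega_2\sin^2j=2\beta^2\aver{\psi^2\eta}+O(1).
\end{equation}
The function $Y=r\eta$ solves $Y''+4Y=B$, where $B=\sin^2r/r$, with $Y(0)=0$
and $Y'(j)=Y(j)/j$. Define
\[
\begin{aligned}
 P(r)&=\int_0^rB(t)\cos2t\,dt=\int_0^r\frac{2\cos2t-\cos4t-1}{4t}\,dt,\\
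 Z(r)&=\int_0^rB(t)\sin2t\,dt=\int_0^r\frac{2\sin2t-\sin4t}{4t}\,dt.
\end{aligned}
\]
For $r\geq1$, we have $P=-\frac14\log r+O(1)$ and $Z=\frac\pi8+O(1/r)$.
Variation of constants gives $2Y=(P-P_0)\sin2r-Z\cos2r$ for some constant
$P_0$. Since $\sin2j=O(1/j)$ and $\cos2j=-1+O(1/j^2)$, the condition at $j$
gives $P_0=P(j)+O(1/j)$. An integration by parts now yields
\[
 \aver{\psi^2\eta}=\frac12\int_0^j\big((P-P_0)Z'-ZP'\big)dr
 =-\int_0^jZP'\,dr+O(1)=\frac{\pi}{32}\log j+O(1).
\]
In the last step we used $(Z-\frac\pi8)P'=O(r^{-2})$. By \eqref{eq:om1},
\begin{equation}\label{eq:om2}
 j\omega_2=\frac\pi{16}\beta^2\log j+O(1).
\end{equation}

\emph{The rays.} Write $m=1+\eps m_1+\eps^2m_2+\cdots$. Then
$m_1=\mathrm{Re}\,[(i\psi'+\frac\mu2\psi)e^{i\tau}]$, and the mean of $m_2$
over $\tau$ is $\omega_2$ plus a quadratic form in $\psi,\psi'$. The first two
orders of \eqref{eq:E} are
\[
 (\partial_r+\partial_\tau)\zeta_1+m_1=0,\qquad
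 (\partial_r+\partial_\tau)\zeta_2+m_2+m_1\partial_\tau\zeta_1=a_2/j .
\]
The first gives $\zeta_1=-\mathrm{Re}\,[W(r)e^{i(\tau-r)}]$ with
\[
 W'=e^{ir}(i\psi'+\tfrac\mu2\psi)=(ie^{ir}\psi)'+\beta e^{ir}\psi .
\]
Let $W=W_1+iW_2$. By the symmetry of $\zeta_1$, the function $W_1$ is odd and
$W_2$ is even. Hence
\[
 W_1=-B+\beta\int_0^r\frac{\sin2t}{2t}\,dt,\qquad W_2'=\beta B+(\psi\cos r)' .
\]
For $r\ge1$, it follows that $W_1=\frac\pi4\beta+O(1/r)$ and $W_2'=O(1/r)$.
Also $W_2(j)-W_2(0)=\frac\beta2\log j+O(1)$. The boundary condition on
$\zeta_1$ is $\mathrm{Re}\,[W(j)e^{-ij}]=0$, that is, $W_2(j)=-W_1(j)/j$.

The mean of $m_1\partial_\tau\zeta_1$ over $\tau$ is
$-\frac12(W_1W_2'-W_2W_1')$. We average the second-order equation over $\tau$
and integrate over $[-j,j]$. The terms in $\zeta_2$ drop out, and
\[
\begin{aligned}
 2a_2&=2j\omega_2-\int_0^j(W_1W_2'-W_2W_1')\,dr+O(1)\\
 &=2j\omega_2-2\int_0^jW_1W_2'\,dr+O(1)
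 \ =\ 2j\omega_2-\frac\pi4\beta^2\log j+O(1).
\end{aligned}
\]
Together with \eqref{eq:om2}, this proves \eqref{eq:twist}.
\end{proof}

\subsection{Choice of the rotation number}

From now on $j$ is fixed, and constants may depend on it. We need numbers $a$
close to $j$ such that
\begin{equation}\label{eq:dioph}
 |d_n(a)|\ge\delta\quad(n\ge2),\qquad n|\sin na|\ge\delta\quad(n\ge1).
\end{equation}
It will be essential that $\delta$ may be much larger than $|a-j|$.

\begin{proposition}\label{prop:arith}
Let $\Lambda\ge1$. For $\delta>0$ small enough, every closed interval
$I\subset[j-\Lambda\delta,j+\Lambda\delta]$ of length at least $\delta/\Lambda$
contains uncountably many numbers $a$ that satisfy \eqref{eq:dioph}.
\end{proposition}
\begin{proof}
We have $d_n(a)=(n^2+j^{-2})^{1/2}\cos(na+\vartheta_n)$ with
$0<\vartheta_n<1/(nj)$. So \eqref{eq:dioph} holds outside the open intervals
$I_{n,k}$ of radius $2\delta/n^2$, centered at $\frac{\pi k}{2n}$ for $k$ even
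and $n\geq1$, and at $\frac{\pi k}{2n}-\frac{\vartheta_n}n$ for $k$ odd and
$n\ge2$. The interval $I_{n,k}$ lies within distance $n^{-2}$ of
$\frac{\pi k}{2n}$.

Call a reduced fraction $k/n$ relevant if $I_{ln,lk}$ meets $I$ for some
$l\ge1$. The least relevant denominator tends to infinity as $\delta\to0$.
Otherwise one fraction would be relevant along a sequence $\delta\to0$. If $l$
stays bounded along a subsequence, then $j$ is the center of some $I_{ln,lk}$.
If $l\to\infty$, then $j=\frac{\pi k}{2n}$. Both cases contradict
Proposition~\ref{prop:nonres}. Hence relevant denominators are at least
$2^{i_0}$, where $i_0\to\infty$ as $\delta\to0$.

To a relevant fraction attach the intervals $I_{ln,lk}$ with
$l\le\delta^{-1/2}$, and the open interval of radius $\delta/n^2$ about
$\frac{\pi k}{2n}$. The latter contains all the other $I_{ln,lk}$. Each
attached interval has length at least $\delta^2/n^2$, and their total length
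is at most $9\delta/n^2$.

A cell of generation $i$ is an interval $[b4^{-i},(b+1)4^{-i})$ with
$b\in\mathbb Z$. Let $\lambda$ be the least integer with
$4^{1-\lambda}\le\delta^2$. Let $B_i$ be the union of the cells of generation
$i+\lambda$ that meet an interval attached to a relevant fraction with
$2^i\le n<2^{i+1}$. Each such fraction contributes a set of measure at most
$27\delta4^{-i}$, within distance $2\cdot4^{-i}$ of $\frac{\pi k}{2n}$. These
points are at least $4^{-i-1}$ apart. Given an arbitrary sequence
$(x_i)_{i\ge i_0}$, we also add to $B_i$ the cell of generation $i+\lambda$
that contains $x_i$, and its two neighbors. Then $B_i$ is empty for $i<i_0$,
and there is an absolute constant $C$ such that
\begin{equation}\label{eq:bad}
 |B_i\cap I'|\le C\delta\,(|I'|+4^{-i})\qquad\mbox{for every interval }I'.
\end{equation}

Replace $I$ by a cell contained in it, of generation $i_1$ and length at least
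$\delta/(8\Lambda)$. Both $i_1$ and $\lambda$ are $O(|\log\delta|)$. For
$i\in\mathbb Z$, let $I_i=I\setminus\bigcup_{h\le i}B_h$. For small $\delta$,
\eqref{eq:bad} gives
\[
 |I\setminus I_{i_1}|\le C\delta\big((i_1+1)|I|+2\cdot4^{-i_0}\big)\le\tfrac12|I| .
\]
For $h>i_1$, the set $I_{h-\lambda}$ is a union of cells of generation $h$.
Hence, again by \eqref{eq:bad},
\[
 |I_{h-1}|-|I_h|\le|B_h\cap I_{h-\lambda}|\le2C\delta|I_{h-\lambda}| .
\]
We claim that $|I_i|\ge\frac14|I_{i-\lambda}|$ for all $i$. This is clear for
$i\le i_1$. For $i>i_1$, put $i'=\max(i-\lambda,i_1)$, so that
$|I_{i'}|\ge\frac12|I_{i-\lambda}|$. By induction,
\[
 |I_{i'}|-|I_i|\le2C\delta\lambda|I_{i-2\lambda}|
 \le8C\delta\lambda|I_{i-\lambda}|\le\tfrac14|I_{i-\lambda}|,
\]
which proves the claim. The sets $I_i$ are thus non-empty, and their closures
have a common point $a$. This point lies in no $I_{n,k}$ and differs from every
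$x_i$. Since the sequence was arbitrary, there are uncountably many such
points.
\end{proof}

\section{The linearized Cauchy problem}\label{sec:lin}

In this section $\eps>0$ is small, $a=a_\eps$, and $U\in\cX$ satisfies
\begin{equation}\label{eq:near}
 \|U-U_\eps\|_\ell\le\eps^3 .
\end{equation}
The integer $\ell$ will be increased finitely many times. Constants denoted by
$C$ or implied by $O(\cdot)$ do not depend on $\eps$ or $U$. We write
$A_1\lesssim A_2$ for $A_1\le C\eps^{-\kappa}A_2$, where $C$ and $\kappa$ may
depend on the order $s$ of the norms involved. A linear operator $V$ that
depends on $U$ is called tame if, for some $\ell$ and all $s$,
\[
 \|Vg\|_s\lesssim\|g\|_{s+\ell}+\|U\|_{s+\ell}\|g\|_\ell .
\]
Compositions of tame operators are tame. We use without further comment the
interpolation inequalities for $C^s$ norms and the standard tame estimates for
products, compositions, and inverses of diffeomorphisms \cite[Part~II]{Ham}.
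Division of an odd function by $r$ costs one derivative.

\subsection{Null coordinates}

The derivative of $F$ with respect to $\phi$ is the wave operator
\[
 Lu=r^{-2}\partial_i(r^2A^{ik}\partial_ku),\qquad
 A=\frac{\rho}{2c^2}\,(T_+\otimes T_-+T_-\otimes T_+),
\]
with indices running over $\tau$ and $r$. Let $S^\pm(\tau,r)=S(\tau,\pm r)$.
Then $T_+S^+=(c+\phi_r)E$, and $T_-S^-$ is the same function evaluated at
$(\tau,-r)$. So $dS^\pm$ are null for $A$ up to multiples of the residual $E$.
Define a symmetric tensor $\tilde A$ by
\[
 \tilde A(dS^\pm,dS^\pm)=0,\qquad\tilde A(dS^+,dS^-)=A(dS^+,dS^-),
\]
and let $\tilde L$ be $L$ with $A$ replaced by $\tilde A$. We have
$\|A-\tilde A\|_1\le C\|E\|_1$, and both tensors are invariant under
$r\mapsto-r$ and under $\tau\mapsto-\tau$.

The functions
\[
 y=\tfrac12(S^++S^-),\qquad x=\tfrac12(S^--S^+)
\]
define a diffeomorphism from $Q$ onto $\T\times[-a,a]$. It is close to the
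identity and commutes with both reflections. Let $J$ be its Jacobian, and put
\[
 R=r\,\big(A(dS^+,dS^-)/2J\big)^{1/2}.
\]
This function is smooth and odd in $x$, and $R=x$ at rest. The change of
variables gives
\begin{equation}\label{eq:flat}
 r^2J^{-1}\tilde Lu=(R^2u_y)_y-(R^2u_x)_x .
\end{equation}

Let $u$ be odd in $\tau$ and even in $r$, with $u_x=0$ at $x=\pm a$. The
functions $m$ and $S_\tau$ take the same values at $r=j$ and $r=-j$, so
\[
 u_r(\tau,j)=y_ru_y=\tfrac12\big(E(\tau,j)-E(\tau,-j)\big)u_y .
\]
The exact boundary condition is restored by the projection
$\Pi u=u-\frac{r^2}{2j}u_r(\tau,j)$. The $r$-component of $(A-\tilde A)du$ is
odd in $r$, so no singularity arises at $r=0$, and we obtain
\begin{equation}\label{eq:errF}
 \|L\Pi u-\tilde Lu\|_0\le C\|E\|_2\|u\|_3 .
\end{equation}

We therefore consider the following problem for $u$ and $\dot\omega\in\R$:
\begin{equation}\label{eq:linF}
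 \tilde Lu+\dot\omega\,\partial_\omega F=f,\qquad u_x=0\quad\mbox{at }x=\pm a .
\end{equation}
Set $z=Ru$ and $w_1=\eps\dot\omega$. By \eqref{eq:flat}, the problem becomes
\begin{equation}\label{eq:z}
 z_{xx}-z_{yy}=qz+\tilde f+w_1f_*,\qquad z|_{x=0}=0,\qquad(z_x-bz)|_{x=a}=0,
\end{equation}
where
\[
 q=\frac{R_{xx}-R_{yy}}R,\quad b=\frac{R_x}{R}\Big|_{x=a},\quad
 \tilde f=-\frac{r^2f}{JR},\quad f_*=\frac{r^2\partial_\omega F}{\eps JR}.
\]
All four functions are smooth. The first two are even in their variables, and
the last two are odd in both $x$ and $y$. The map $f\mapsto\tilde f$ is tame,
and $\|(q,b,f_*)\|_s\lesssim\|U\|_{s+\ell}$. In the $C^1$ norm,
\begin{equation}\label{eq:coef}
\begin{gathered}
 q=\eps q_1(x)\cos y+O(\eps^2),\qquad b=1/j+\eps b_1\cos y+O(\eps^2),\\
 f_*=-2\sin x\sin y+\eps f_1(x)\sin2y+O(\eps^2),
\end{gathered}
\end{equation}
with $q_1,b_1,f_1$ bounded. To see this, take first $U=U_\eps$, rescale $x$ by
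the factor $j/a=1+O(\eps^2)$, and apply Taylor's formula in $\eps$. By
Proposition~\ref{prop:formal}, the first-order terms of $q$ and $b$ have
frequencies $\pm1$. Since $\partial_\omega F=-2\eps\psi\sin\tau+O(\eps^2)$, the
leading term of $f_*$ is as stated, and the next term has frequencies
$0,\pm2$. Parity gives \eqref{eq:coef}. Passing from $U_\eps$ to $U$ changes
these functions by $O(\eps^2)$, by \eqref{eq:near}.

\subsection{The redundant condition at the wall}

\begin{proposition}\label{prop:wall}
There is a constant $C_*\ge1$ with the following property. If $\eps$ is small
and $a_\eps$ satisfies \eqref{eq:dioph} with $\delta=C_*\eps^2$, then
\eqref{eq:linF} has a tame solution operator $f\mapsto(u,\dot\omega)$. Here $f$
and $u$ are smooth, odd in $\tau$ and even in $r$.
\end{proposition}
\begin{proof}
\emph{From the center to the wall.} Let $D=|\partial_y|$, and let $|\cdot|_s$ be
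the norm of $H^s(\T)$. We use $x$ as the evolution variable. The solution of
$z_{xx}-z_{yy}=qz+g$ with Cauchy data $(z,z_x)=(0,w)$ at $x=0$ is determined by
the Volterra equation
\begin{equation}\label{eq:volterra}
 z(x)=\frac{\sin xD}{D}\,w+\int_0^x\frac{\sin(x-x')D}{D}\,(qz+g)(x')\,dx' .
\end{equation}
It depends tamely on $(w,g)$. Indeed, Gronwall's lemma bounds the
$y$-derivatives of $z$ and $z_x$, and the equation gives the remaining
derivatives. When $g=0$,
\[
 D(z_x-bz)|_{x=a}=D\cos(aD)w+K[q,b]w,
\]
where
\[
 K[q,b]w=D\int_0^a\cos\big((a-x)D\big)(qz)(x)\,dx-D\big(bz(a)\big).
\]
The map $w\mapsto z$ is bounded from $L^2$ to $C([0,a];H^1)$, and $C^1$
functions are multipliers of $H^1$. So the Neumann series of
\eqref{eq:volterra} shows that $K[q,b]$ is a bounded operator on $L^2(\T)$ and
an entire function of $(q,b)\in C^1$, with bounds uniform in $a$. For
$(q,b)=(0,1/j)$, the operator $D\cos(aD)+K$ multiplies $\sin ny$ by $d_n(a)$.

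For $w=\sum_{n\ge1}w_n\sin ny$, let $z^w$ be the solution with source $w_1f_*$
and Cauchy data $(0,w-w_1\sin y)$. Thus the first coefficient of $w$ represents
the change of frequency. Put
\[
 Nw=D(z^w_x-bz^w)|_{x=a}.
\]
Let $\tilde z$ be the solution with source $\tilde f$ and zero Cauchy data.
Then $z^w+\tilde z$ solves \eqref{eq:z} if and only if
\begin{equation}\label{eq:N}
 Nw=-D(\tilde z_x-b\tilde z)|_{x=a}.
\end{equation}

\emph{Inversion in $L^2$.} By \eqref{eq:coef}, in the basis $(\sin ny)_{n\ge1}$,
\[
 N=N_0+\eps N_1+O(\eps^2),\qquad N_0=\mathrm{diag}\,(d_*,d_2(a),d_3(a),\dots).
\]
The remainder is measured in the operator norm of $L^2$. The operator $N_1$ is
uniformly bounded, and its entries vanish unless their indices differ by
exactly $1$. The number $d_*$ equals $z'(j)-z(j)/j$, where $z''+z=-2\sin x$
with zero data at $0$. Multiplying this equation by $\sin x$ and integrating,
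we get $d_*\sin j=-2\int_0^j\sin^2x\,dx\ne0$.

Choose $\sigma\in(0,1)$ such that $2\sigma\leq|d_*|$ and
$2\sigma\le|d_n(j)|$ for $n=2,3,4$. Let
\[
 \cS=\{n\ge2:\ |d_n(a)|<\sigma\}.
\]
This set contains no two consecutive integers. Indeed, if $n,n+1\in\cS$, then
$|\cos na|$ and $|\cos(n+1)a|$ are at most $2/n$, so $|\sin a|\le4/n$. As
$|\sin a|>0.9$, this forces $n\le4$, contrary to the choice of $\sigma$.

Write $N$ in blocks according to $\cS$ and its complement. The block on the
complement has an inverse of norm at most $2/\sigma$. The off-diagonal blocks
are $O(\eps)$. The block of $N_1$ on $\cS$ vanishes. Hence the Schur complement
on $\cS$ differs from $\mathrm{diag}(d_n(a))_{n\in\cS}$ by an operator of norm
at most $C_0\eps^2$. No arithmetic condition on $a$ has been used to obtain
$C_0$. Take $C_*=2C_0+1$. Then \eqref{eq:dioph} shows that $N$, on the domain
of $N_0$, is invertible and that
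\begin{equation}\label{eq:inv}
 |N^{-1}g|_0\le C\eps^{-2}|g|_0 .
\end{equation}

\emph{Higher derivatives.} Conjugating $K[q,b]$ by a translation in $y$ replaces
$(q,b)$ by their translates. Differentiating $s$ times with respect to the
translation and interpolating, we see that the $s$-fold commutator of $K$ with
$\partial_y$ has norm at most $C_s(1+\|(q,b)\|_{s+1})$. The first column of $N$
is the smooth function $N\sin y$. Therefore the entries of $N$ satisfy
\[
 |N_{nk}|\lesssim\|U\|_{s+\ell}\,|n-k|^{-s}\qquad(n\ne k).
\]
Let $D_M=\min(D,M)$, a bounded operator that preserves the domain of $N_0$. For
$s\ge1$,
\[
 |\min(n,M)^s-\min(k,M)^s|\le C_s\big(|n-k|\,k^{s-1}+|n-k|^s\big).
\]
By Young's inequality, after an increase of $\ell$ and uniformly in $M$,
\[
 |[D_M^s,N]w|_0\lesssim|w|_{s-1}+\|U\|_{s+\ell}|w|_0 .
\]
We apply \eqref{eq:inv} to $ND_M^sw$, let $M\to\infty$, and argue by induction
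on $s$. This shows that $w$ is smooth when $Nw$ is smooth, with
\[
 |w|_s\lesssim|Nw|_s+\|U\|_{s+\ell}|Nw|_0 .
\]
So \eqref{eq:N} has a smooth solution that depends tamely on $f$. The function
$z=z^w+\tilde z$ is odd in $x$ and in $y$, by uniqueness for the Cauchy problem.
Hence $u=z/R$ is smooth and has the required parities, and
$(u,w_1/\eps)$ solves \eqref{eq:linF}.
\end{proof}

We call $\eps>0$ \emph{admissible} if $a_\eps$ satisfies \eqref{eq:dioph} with
$\delta=C_*\eps^2$.

\subsection{A Newton step with fixed rotation number}

Condition \eqref{eq:dioph} is not open, so $a$ must stay fixed during the
iteration. This is possible when $a_2\ne0$.

\begin{proposition}\label{prop:step}
Assume that $a_2\ne0$. There are integers $\ell,\kappa\ge3$ with the following
property. If $\eps$ is small and admissible and
$\|U-U_\eps\|_\ell\le\eps^\kappa$, then there is $\xi\in\cX$ such that, with
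$G=G(U,a_\eps)$,
\begin{gather}
 \|G\|_s+\|\xi\|_s\lesssim\|U\|_{s+\ell}\quad\mbox{for all }s,\label{eq:high}\\
 \|\xi\|_0\lesssim\|G\|_\ell,\qquad
 \|G+D_UG(U,a_\eps)\xi\|_0\lesssim\|G\|_\ell^2 .\label{eq:low}
\end{gather}
\end{proposition}
\begin{proof}
Let $G'$ be the derivative with respect to both $U$ and $a$ at $(U,a_\eps)$. We
first invert it approximately, allowing $a$ to vary. Given $g=(f,e)\in\cY$,
take $(u,\dot\omega)$ from Proposition~\ref{prop:wall} and put
$\dot\phi=\Pi u$. Let $\dot m$ be the derivative of $m$ in the direction
$(\dot\phi,\dot\omega)$. The linearized eikonal equation is
\[
 (\partial_r+m\partial_\tau)\dot\zeta-\dot a/j=e-\dot mS_\tau .
\]
If $\dot\zeta=\Gamma(S,r)$, then
$(\partial_r+m\partial_\tau)\dot\zeta=\Gamma_r+E\Gamma_S$. Moreover $S=y\mp a$
at $r=\pm j$. Once the term $E\Gamma_S$ is dropped, the equation and the
boundary condition on $\dot\zeta$ form the problem \eqref{eq:transport}. By
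\eqref{eq:cohom} and $|\sin na|\ge\eps^2/n$, it has a tame solution operator.
We have thus defined a tame operator
$Vg=(\dot\phi,\dot\omega,\dot\zeta,\dot a)$ with values in $\cX\times\R$. In
view of \eqref{eq:errF}, there are $\ell_0$ and $\kappa_0$ such that, under
\eqref{eq:near} with $\ell=\ell_0$,
\begin{equation}\label{eq:V}
 \|G'Vg-g\|_0\lesssim\|G\|_{\ell_0}\|g\|_{\ell_0},\qquad
 |\alpha(Vg)|\le C\eps^{-\kappa_0}\|g\|_{\ell_0}.
\end{equation}
Here $\alpha(\cdot)$ denotes the $a$-component.

Let $\ell=\ell_0+2$, $\kappa=\kappa_0+3$, and
$\Theta=\partial_\eps(U_\eps,a_\eps)$. By Proposition~\ref{prop:formal},
$G'\Theta$ vanishes to infinite order in $\eps$ when $U=U_\eps$. For
$\|U-U_\eps\|_\ell\le\eps^\kappa$, we thus have
$\|G'\Theta\|_{\ell_0}=O(\eps^\kappa)$. Put $\tilde\Theta=\Theta-VG'\Theta$. By
\eqref{eq:V} and tameness,
\[
 \alpha(\tilde\Theta)=2a_2\eps+O(\eps^2),\qquad
 \|G'\tilde\Theta\|_0\lesssim\|G\|_{\ell},\qquad
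 \|\tilde\Theta\|_s\lesssim\|U\|_{s+\ell}.
\]
Since $a_2\neq0$, we may define $\xi$ by
\[
 (\xi,0)=-VG+\frac{\alpha(VG)}{\alpha(\tilde\Theta)}\,\tilde\Theta .
\]
The absolute value of the quotient is $\lesssim\|G\|_{\ell_0}$. The estimates
\eqref{eq:high} and \eqref{eq:low} follow.
\end{proof}

\section{Exact periodic solutions}\label{sec:exact}

We can now state the main result. By dilation, it applies to a ball of any
radius.

\begin{theorem}[Periodic sound waves]\label{thm:main}
Let $p$ be smooth near $1$, with $p'(1)=1$ and $\beta\neq0$. Let $j$ be a
positive root of $\tan j=j$ for which $a_2\ne0$. This excludes at most finitely
many roots. Let $X\subset\R^3$ be the ball of radius $j$, and let
$k\in\mathbb N$. Then there is a set $\cA\subset(0,1)$ with the following
properties.
\begin{enumerate}
\item[(i)] For each $\eta>0$ and all small $\eps_0>0$, the set
$\cA\cap[\eps_0,(1+\eta)\eps_0]$ is uncountable.
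\item[(ii)] For each $\eps\in\cA$, the system \eqref{eq:euler} has a
spherically symmetric, irrotational solution
$(\rho,v)\in C^\infty(\R\times\overline X)$ with least period $2\pi/\omega$ in
time, where $\omega=1+O(\eps^2)$. In $C^k(\R\times\overline X)$,
\[
 \rho=1-\eps\psi\cos\omega t+O(\eps^2),\qquad
 v=\eps\nabla\psi\,\sin\omega t+O(\eps^2).
\]
\item[(iii)] Different values of $\eps\in\cA$ give different solutions.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:twist}, $a_2\neq0$ for all large roots. Let $\cA$ be
the set of sufficiently small admissible amplitudes. The map
$\eps\mapsto a_\eps$ is strictly monotone for small $\eps>0$. It sends
$[\eps_0,(1+\eta)\eps_0]$ to an interval whose length and distance to $j$ are
both of order $\eps_0^2$. Proposition~\ref{prop:arith}, with
$\delta=C_*(1+\eta)^2\eps_0^2$ and $\Lambda$ large and independent of $\eps_0$,
gives (i).

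For (ii), fix $\eps\in\cA$. We use Moser's iteration \cite{Mos}, and give the
details because the constants depend on $\eps$. Proposition~\ref{prop:step}
remains true when $\ell$ is increased, so we assume that $\ell\ge k+1$. There
are smoothing operators $\Sigma_\theta:\cX\to\cX$, $\theta\ge1$, with
\[
 \|\Sigma_\theta\xi\|_{s+i}\le C\theta^{i+1}\|\xi\|_s\quad(i\ge0),\qquad
 \|\xi-\Sigma_\theta\xi\|_s\le C\theta^{1-i}\|\xi\|_{s+i}\quad(i\ge1).
\]
To obtain them, symmetrize the usual smoothing operators on $Q$. Then restore
the boundary conditions with $\Pi$ and with
$\zeta\mapsto\zeta-\frac r{2j}(\zeta(\tau,j)-\zeta(\tau,-j))$, at the cost of
one derivative.

Let $\theta_0=\eps^{-M}$, with $M$ to be chosen, and
$\theta_{n+1}=\theta_n^{3/2}$. Starting from $U^0=U_\eps$, define
\[
 G^n=G(U^n,a_\eps),\qquad U^{n+1}=U^n+\Sigma_{\theta_n}\xi^n,
\]
where $\xi^n$ is given by Proposition~\ref{prop:step} at $U^n$. Put
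$d=2\ell+4$ and $s_1=2\ell(d+10)$. We prove by induction that
\begin{equation}\label{eq:ind}
 \|U^n-U^0\|_\ell\le\sum_{i<n}\theta_i^{-8},\qquad
 \|U^n\|_{s_1+\ell}\le\theta_n^{d},\qquad\|G^n\|_0\le\theta_n^{-10}.
\end{equation}
For any fixed $M\geq\kappa$ and small $\eps$, this holds at $n=0$ by
Proposition~\ref{prop:formal}, and the first bound keeps $U^n$ in the range of
Proposition~\ref{prop:step}.

Assume \eqref{eq:ind} at step $n$. By \eqref{eq:high},
\begin{equation}\label{eq:growth}
 \|U^{n+1}\|_{s+\ell}\lesssim\theta_n^{\ell+1}\|U^n\|_{s+\ell}
 \qquad\mbox{for every }s.
\end{equation}
Also $\|G^n\|_{s_1}+\|\xi^n\|_{s_1}\lesssim\theta_n^d$. Interpolation and
\eqref{eq:low} give, in turn,
\[
 \|G^n\|_\ell\lesssim\theta_n^{-19/2},\qquad
 \|\xi^n\|_0\lesssim\theta_n^{-19/2},\qquad
 \|\xi^n\|_\ell\lesssim\theta_n^{-9}.
\]
Moreover
$\|\xi^n-\Sigma_{\theta_n}\xi^n\|_\ell\lesssim\theta_n^{1+\ell-s_1+d}\le\theta_n^{-18}$.
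Hence $\|U^{n+1}-U^n\|_\ell\lesssim\theta_n^{-9}$. By Taylor's formula and
\eqref{eq:low},
\[
 \|G^{n+1}\|_0\lesssim\|G^n\|_\ell^2+\|\xi^n-\Sigma_{\theta_n}\xi^n\|_2
 +\|\Sigma_{\theta_n}\xi^n\|_2^2\lesssim\theta_n^{-18}.
\]
In these estimates, and in \eqref{eq:growth} for $s=s_1$, the implied constants
are bounded by a power of $1/\eps$ that depends on neither $n$ nor $M$. We fix
$M$ so that they are at most $\theta_0$. Since $\ell+2+d=\frac32d$ and
$\theta_n^{-17}\le\theta_{n+1}^{-10}$, this proves \eqref{eq:ind} at step $n+1$.

For an arbitrary $s$, the constant in \eqref{eq:growth} is at most $\theta_n$
for large $n$. Thus $\|U^n\|_{s+\ell}+\|\xi^n\|_s\le C(s,\eps)\theta_n^d$, with
$d$ independent of $s$. Interpolating with the bound on $\|\xi^n\|_0$, we get
$\|\xi^n\|_s\le C(s,\eps)\theta_n^{-2}$ for every $s$. So $U^n$ converges in
every norm to some $U\in\cX$ with
\[
 G(U,a_\eps)=0,\qquad\|U-U_\eps\|_\ell\le\eps^3 .
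\]
The formulas \eqref{eq:bern} give the solution and its expansion. The expansion
shows that the first time harmonic of $\rho$ does not vanish, so $2\pi/\omega$
is the least period. This proves (ii).

Finally, $(\rho,v)$ determines $\omega$ and the sound rays, and therefore the
rotation number $2a_\eps$. As $\eps\mapsto a_\eps$ is injective, (iii) follows.
\end{proof}

\begin{remark}\rm
For plane waves between two walls, every harmonic of an eigenfrequency is again
an eigenfrequency. The analogue of Proposition~\ref{prop:nonres} then fails for
all $n$, in agreement with \cite{Lax}. Theorem~\ref{thm:main} shows that
neither the breakdown of all small solutions nor the decay theorem of \cite{GL}
extends to radial flows in a ball.
\end{remark}

\begin{remark}\rm
The velocity is radial, so the same solutions describe a gas in any cone with
vertex at the center, closed by a spherical cap. Their mean density is
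$1+O(\eps^2)$. For $p=\rho^\gamma/\gamma$ it can be made exactly $1$, by
multiplying $\rho$ by a constant $\lambda$ and multiplying $v$ and $\omega$ by
$\lambda^{(\gamma-1)/2}$.
\end{remark}

\begin{remark}\rm
The set $\cA$ has Lebesgue measure zero, because \eqref{eq:dioph} forces
$a_\eps/\pi$ to be badly approximable. We have not proved existence for a set
of amplitudes of positive measure, and we have not examined $a_2$ for the
finitely many modes left out by \eqref{eq:twist}. No claim is made about
stability or about non-radial modes.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{Bal} G.~Bal, Cauchy problem for ultrasound-modulated EIT,
\emph{Anal. PDE} 6 (2013), 751--775; arXiv:1201.0972.

\bibitem{Bam} D.~Bambusi, Lyapunov center theorem for some nonlinear PDE's: a
simple proof, \emph{Ann. Scuola Norm. Sup. Pisa} 29 (2000), 823--837.

\bibitem{Che} W.~Chester, Acoustic resonance in spherically symmetric waves,
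\emph{Proc. R. Soc. Lond. A} 434 (1991), 459--463.

\bibitem{CM} D.~Christodoulou and S.~Miao, \emph{Compressible Flow and Euler's
Equations}, International Press, 2014.

\bibitem{CW} W.~Craig and C.~E.~Wayne, Newton's method and periodic solutions
of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993),
1409--1498.

\bibitem{GL} J.~Glimm and P.~D.~Lax, Decay of solutions of systems of nonlinear
hyperbolic conservation laws, \emph{Mem. Amer. Math. Soc.} 101 (1970).

\bibitem{Ham} R.~S.~Hamilton, The inverse function theorem of Nash and Moser,
\emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{IP} G.~Iooss and P.~Plotnikov, Asymmetrical three-dimensional
travelling gravity waves, \emph{Arch. Ration. Mech. Anal.} 200 (2011), 789--880.

\bibitem{Lax} P.~D.~Lax, Development of singularities of solutions of nonlinear
hyperbolic partial differential equations, \emph{J. Math. Phys.} 5 (1964),
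611--613.

\bibitem{MRS} A.~Majda, R.~Rosales and M.~Schonbek, A canonical system of
integrodifferential equations arising in resonant nonlinear acoustics,
\emph{Stud. Appl. Math.} 79 (1988), 205--262.

\bibitem{Mos} J.~Moser, A rapidly convergent iteration method and non-linear
partial differential equations I, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966),
265--315.

\bibitem{Peg} R.~L.~Pego, Some explicit resonating waves in weakly nonlinear
gas dynamics, \emph{Stud. Appl. Math.} 79 (1988), 263--270.

\bibitem{PS} Y.~Peres and W.~Schlag, Two Erd\H{o}s problems on lacunary
sequences: chromatic number and Diophantine approximation, \emph{Bull. Lond.
Math. Soc.} 42 (2010), 295--300.

\bibitem{PT} P.~I.~Plotnikov and J.~F.~Toland, Nash--Moser theory for standing
water waves, \emph{Arch. Ration. Mech. Anal.} 159 (2001), 1--83.

\bibitem{Qu} P.~Qu, Time-periodic solutions to quasilinear hyperbolic systems
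with time-periodic boundary conditions, \emph{J. Math. Pures Appl.} 139 (2020),
356--382.

\bibitem{Rie} B.~Riemann, \"Uber die Fortpflanzung ebener Luftwellen von
endlicher Schwingungsweite, \emph{Abh. K\"onigl. Ges. Wiss. G\"ottingen} 8
(1860).

\bibitem{SMA} B.~R.~Seymour, M.~P.~Mortell and D.~E.~Amundsen, Resonant
oscillations of an inhomogeneous gas between concentric spheres,
\emph{Proc. R. Soc. A} 467 (2011), 2149--2167.

\bibitem{Sid} T.~C.~Sideris, Formation of singularities in three-dimensional
compressible fluids, \emph{Comm. Math. Phys.} 101 (1985), 475--485.

\bibitem{TY1} B.~Temple and R.~Young, A paradigm for time-periodic sound wave
propagation in the compressible Euler equations, \emph{Methods Appl. Anal.} 16
(2009), 341--364.

\bibitem{TY2} B.~Temple and R.~Young, The nonlinear theory of sound,
arXiv:2305.15623.

\bibitem{Zeh} E.~Zehnder, Generalized implicit function theorems with
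applications to some small divisor problems I, \emph{Comm. Pure Appl. Math.} 28
(1975), 91--140.

\end{thebibliography}
}

\end{document}
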